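\documentclass[11pt,twoside]{amsart}

\usepackage{amsfonts,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\BZ}{{\bf Z}}
\newcommand{\BR}{{\bf R}}
\newcommand{\BC}{{\bf C}}
\newcommand{\BS}{{\bf S}}
\newcommand{\BH}{{\bf H}}
\newcommand{\cs}{\mathbin{\#}}

\begin{document}

\title[Conformally flat connected sums]{Stable and virtual conformal flatness of closed 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A Riemannian metric is \emph{conformally flat} if near every point it is a positive multiple of a Euclidean metric. In dimension three, Liouville's theorem identifies conformal classes of such metrics with \emph{M\"obius structures}: atlases with values in $\BS^3$ and transition maps in the full M\"obius group $G$. A M\"obius structure on $M$ has a holonomy representation $\rho : \pi_1(M) \to G$ and a $\rho$-equivariant developing map $\widetilde{M} \to \BS^3$. Five of the eight Thurston geometries are conformally flat, and R. Kulkarni \cite{kul} showed that a connected sum of conformally flat manifolds is conformally flat. On the other hand, W. Goldman found an obstruction which persists in all finite covers:

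\begin{theorem}[\cite{gol}]
\label{thm.goldman}
A closed $3$-manifold with Nil or Sol geometry carries no conformally flat metric.
\end{theorem}

Obstructions of this kind may disappear after a connected sum. C. Taubes \cite{tau} proved that every closed oriented $4$-manifold becomes anti-self-dual after summing with enough copies of $\overline{\bf CP}{}^2$. M. Kapovich \cite{kap04} proved that for every closed spin $4$-manifold $M$ there is a closed manifold $M'$ with $M \cs M'$ conformally flat, and the $3$-dimensional statement is due to S. Hwang \cite{hwa}. In these last two results $M'$ is produced by the construction and depends on $M$.

We show here that in dimension three, copies of the simplest possible summand suffice, as in Taubes' theorem, and we determine which holonomies can occur. Write $H = \BS^1 \times \BS^2$, and call a summand $H$ a \emph{handle}. For an oriented manifold $X$, write $kX$ for the connected sum of $k$ copies of $X$, all with the same orientation. A representation $\rho : \pi_1(M) \to G$ has Stiefel--Whitney classes $w_i(\rho)$, defined in \S \ref{sec.mobius}.

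\begin{theorem}
\label{thm.main}
Let $M$ be a closed, connected $3$-manifold and let $\rho : \pi_1(M) \to G$ be a representation. The following are equivalent:
\begin{enumerate}
\item For some $k$, there is a M\"obius structure on $M \cs kH$ whose holonomy restricts to $\rho$ on the free factor $\pi_1(M)$.
\item $w_1(\rho) = w_1(M)$ and $w_2(\rho) = w_2(M)$.
\end{enumerate}
\end{theorem}

The proof occupies sections \ref{sec.ball} and \ref{sec.remove}. We first construct a structure branched to order three along a link, and then trade each branch curve for handles. Condition (2) can always be met, which gives the following.

\begin{corollary}
\label{cor.stable}
For every closed, connected $3$-manifold $M$, orientable or not, $M \cs kH$ is conformally flat for all sufficiently large $k$.
\end{corollary}

Our value of $k$ depends on $M$. The number of handles needed \emph{per copy} of $M$, however, has a universal bound.

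\begin{theorem}
\label{thm.ratio}
There is a constant $C$ with the following property. For every closed, connected, oriented $3$-manifold $M$ there is $N_0$ such that $NM \cs kH$ is conformally flat whenever $N \geq N_0$ and $k \geq CN$.
\end{theorem}

This bound bears on the existence problem for finite covers. Kapovich \cite{kap93} conjectured that a closed $3$-manifold with no Nil or Sol summand has a conformally flat, and even Kleinian, finite cover, and he proved this for a large class of Haken manifolds. In section \ref{sec.covers} we deduce from Theorem \ref{thm.ratio} that a reducible manifold always has a conformally flat finite cover, with no hypothesis at all on its summands.

\begin{theorem}
\label{thm.virtual}
Every closed, connected $3$-manifold which is not aspherical has a conformally flat finite cover.
\end{theorem}

For example, the connected sum of two Sol manifolds is virtually conformally flat, although neither summand is. The structures we construct are not Kleinian (Remark \ref{rem.kleinian}), and we do not address the aspherical case of Kapovich's conjecture.

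\subsection{Sources of the method}

Theorem \ref{thm.main} is a stable, $3$-dimensional counterpart of the theorem of Gallo, Kapovich, and Marden \cite{gkm} on holonomies of complex projective structures. M\"obius structures with singularities along links were studied by F. Luo \cite{luo}. Closing up a tube by a circle bundle over a surface is in the spirit of the necklace constructions of \cite{glt} and \cite{kap93}. Lemma \ref{lem.cobordism} combines bubbling of projective structures with an idea from Eliashberg and Mishachev's wrinkling \cite{em}, namely concentrating singularities on small unknotted spheres. The move in Lemma \ref{lem.knot} is modeled on the one used for simple branched covers by Hilden \cite{hil} and Montesinos \cite{mon}. The use of dual spheres is the light bulb trick.

\section{Preliminary definitions and results}

This section introduces branched M\"obius structures and a surgery which straightens their branch curves. We use homeomorphisms throughout; in dimension three, homeomorphic smooth manifolds are diffeomorphic.

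\subsection{M\"obius structures and flat circle bundles}
\label{sec.mobius}

The group $G$ deformation retracts to $\mathrm{O}(4)$. The flat $\BS^3$-bundle $E_\rho \to M$ associated to $\rho$ is therefore the sphere bundle of a rank-$4$ vector bundle $V_\rho$, and we set $w_i(\rho) = w_i(V_\rho)$. Let $\nu$ be the vertical tangent bundle of $E_\rho$, which is also the normal bundle of the horizontal foliation. For any section $s$,
\begin{equation}
\label{eqn.stable}
s^*\nu \oplus \BR \cong V_\rho .
\end{equation}

In cylindrical coordinates about a line $\ell \subset \BR^3$, the Euclidean metric is
$$ dx^2 + dy^2 + y^2 d\theta^2 = y^2 \left( \frac{dx^2+dy^2}{y^2} + d\theta^2 \right) .$$
Thus $\BR^3 \setminus \ell$ is conformal to $\BH^2 \times \BR/2\pi\BZ$, and its $w$-fold cyclic cover is conformal to $\BH^2 \times \BR/2\pi w \BZ$. The line $\ell$ lies in the ideal boundary of $\BH^2$, and a round sphere centered on $\ell$ corresponds to the product of a geodesic with the circle. Consequently a flat bundle over a hyperbolic surface, with fiber $\BR/2\pi w\BZ$ and holonomy acting by rotations, carries a M\"obius structure.

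\subsection{Branched structures}

We use two models for a neighborhood of a branch curve.

\begin{definition}
Let $w \geq 1$ be an integer.
\begin{enumerate}
\item Let $\kappa \subset \BR^3$ be a polygonal knot with closed tubular neighborhood $U$. A \emph{polygonal tube of type $(\kappa,U,w)$} is a solid torus $T$ with a $w$-fold cyclic covering $T \to U$, branched with local degree $w$ along $\kappa$. The complement in $T$ of the core carries the pulled-back M\"obius structure.
\item For $\lambda, R > 0$, consider the funnel $\BR/\BZ \times [R,\infty)$ with hyperbolic metric $\lambda^2 \cosh^2 r \, dt^2 + dr^2$. Take the flat $\BR/2\pi w\BZ$-bundle over it with holonomy $\alpha \in \BR/2\pi w\BZ$, and add a circle at $r = \infty$ to obtain a solid torus in which the fibers are meridians. This is a \emph{round tube} of \emph{size} $(\lambda,R)$ and \emph{rotation} $\alpha$.
\end{enumerate}
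A \emph{branched M\"obius structure} on a compact $3$-manifold $X$ consists of a link in the interior of $X$ and a M\"obius structure on its complement, such that the components of the link have disjoint neighborhoods isomorphic to polygonal or round tubes. The components are the \emph{branch curves}, and $w$ is the \emph{order} of a branch curve.
\end{definition}

Polygonal tubes are oriented by their maps to $\BR^3$. When $X$ is oriented, we orient the base and fiber of each round tube so that the product orientation is that of $X$.

\begin{remark}
\label{rem.tame}
Suppose a tube is as in (1) except that $\kappa$ is only a tame knot. Compose the covering with a homeomorphism of $U$, equal to the identity near $\partial U$, which carries $\kappa$ to a polygon. The tube becomes polygonal, and nothing changes near its boundary. We make this adjustment without further mention.
\end{remark}

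A \emph{dual sphere} for a branch curve $K$ is an embedded $2$-sphere which meets $K$ transversely in one point and misses the other branch curves. If $X$ is oriented, a regular neighborhood of the union of $K$ and a dual sphere is a punctured copy of $H$. Hence
\begin{equation}
\label{eqn.lightbulb}
X = X' \cs (\BS^1 \times \BS^2), \qquad K = \BS^1 \times \{ \mathrm{pt} \},
\end{equation}
with the other branch curves lying in the summand $X'$.

\subsection{Necks and rounding}
\label{sec.necks}

Let $x$ and $x'$ be distinct points on polygonal branch curves of the same order $w$. Assume the polygons make the same angle at these points; the angle at an interior point of an edge is $\pi$. Take small round balls $B$ and $B'$ centered at the images of $x$ and $x'$, each meeting its polygon in two radii. Their preimages in the tubes are balls. A pair of radii has a plane of symmetry, so there is an orientation-reversing similarity taking $B'$ with its radii to $B$ with its radii. Let $\varphi \in G$ be this similarity followed by the inversion in $\partial B$.

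The map $\varphi$ preserves orientation and sends the exterior of $B'$ to the interior of $B$. Remove the two preimage balls, and glue the resulting spheres by a lift of $\varphi$. The M\"obius structures match along the spheres. The inversion preserves lines through the center of $B$, so each edge arriving at $\partial B$ is continued in a straight line by an edge leaving $\partial B'$. We call this operation a \emph{neck} joining $x$ to $x'$. Topologically it is an oriented connected sum, or the addition of a handle if $x$ and $x'$ lie in the same component.

For an edge $e$ of a polygon, let $\tau_e$ be the angle between the two planes spanned by $e$ and one of its neighboring edges.

\begin{lemma}
\label{lem.round}
Let $T$ be a polygonal tube of type $(\kappa,U,w)$, where $\kappa$ has $v$ vertices. Then $T \cs vH$ has a branched structure, equal to the given one near $\partial T$, all of whose branch curves are round of order $w$. Their number and sizes do not depend on $w$. For suitable signs, the sum of their rotations is congruent modulo $\pi$ to $\sum_e \pm \tau_e$, summed over the edges of $\kappa$.
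\end{lemma}

\begin{proof}
For each vertex $x$ of $\kappa$, choose an isosceles triangle whose apex angle is the angle of $\kappa$ at $x$. The $w$-fold cyclic cover of $\BS^3$ branched along this triangle is a $3$-sphere. Join $x$ to the apex by a neck, and join the two base vertices to each other by a second neck. This adds one handle for each $x$ and eliminates all vertices.

Each new branch curve is a cyclic chain of straight segments, and each segment runs between two disjoint spheres centered on its line. By \S \ref{sec.mobius}, such a segment is an ideal boundary arc of a strip in $\BH^2$ bounded by two geodesics at positive distance, and near the segment the structure is the product of the strip with $\BR/2\pi w\BZ$. The necks glue consecutive products by isometries of the two factors. The strips of a chain thus form a complete hyperbolic annulus with a closed geodesic, and the branch curve is one of its two ideal boundary circles. So the curve is round. The strips, and the thickness available for the tubes, are determined by the polygons, balls, and similarities in $\BR^3$, which we choose independently of $w$.

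Finally, the plane of a vertex marks an angle $\theta$ modulo $\pi$ along each adjacent edge, and the necks match these planes. Modulo $\pi$, the rotation of a chain is therefore the sum over its edges of the signed angles between the planes at the two ends. The edges of the triangles contribute zero.
\end{proof}

We call this procedure \emph{rounding}. A dual sphere for the core of $T$ which avoids the balls at the vertices is, after rounding, a dual sphere for one of the new curves.

\section{Every immersed sphere bounds a branched ball}
\label{sec.ball}

\subsection{Filling a spherical boundary}

\begin{proposition}
\label{prop.fill}
Let $X$ be a compact $3$-manifold with a branched M\"obius structure, and let $S$ be a spherical boundary component on which the developing map is a smooth immersion. Then the structure, and the developing map near $S$, extend over a ball glued to $S$. The new branch curves are polygonal of order $3$.
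\end{proposition}

Fix orientations of $\BS^2$ and $\BS^3$, so that an immersion $\BS^2 \to \BS^3$ has a positive normal direction. A \emph{branched track} from an immersion $f$ to an immersion $f'$ is a map $\BS^2 \times [0,1] \to \BS^3$ with the following properties. It restricts to $f$ and $f'$ at the two ends, and leaves $f$ on its positive side. It is an orientation-preserving local embedding outside an interior link. Near each component of the link, it is a $3$-fold cyclic branched covering of a tubular neighborhood of a tame knot. Branched tracks can be concatenated.

\begin{lemma}
\label{lem.cobordism}
If $f$ and $f'$ are regularly homotopic, then there is a branched track from $f$ to $f'$.
\end{lemma}

\begin{proof}
Let $e : \BS^2 \times (-\delta,\delta) \to \BS^3$ be the normal exponential map of $f$. Choose smooth closed discs $D_1, \ldots, D_m$, with $m \geq 5$, whose interiors cover $\BS^2$. For small discs and small $\delta$, the map $e$ is an immersion and embeds a neighborhood of each $D_j \times (-\delta,\delta)$. For a smooth function $a$, write $f_a(x) = e(x,a(x))$.

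We will construct a track from $f_a$ to $f_{a'}$ whenever $|a|, |a'| < \delta/8$. This suffices. Indeed, every immersion $C^1$-close to $f$ is such a graph, up to a reparametrization isotopic to the identity. The existence of tracks in both directions is then an equivalence relation with open classes.

For $\eta > 0$, the restriction of $e$ gives an unbranched track from $f_a$ to $f_{a+\eta}$; call it a \emph{collar}. Now let $u$ be smooth, positive on the interior of some $D_j$, and zero elsewhere. Put $b = a - u$. We describe a track from $f_{a-\eta}$ to $f_{b+\eta}$. The lens
$$ P = \{ e(x,s) \ : \ x \in D_j, \ b(x) \leq s \leq a(x) \} $$
is a tame ball in $\BS^3$. Its boundary consists of the discs $f_a(D_j)$ and $f_b(D_j)$, which meet along an unknot $c$. The double cover of $\BS^3$ branched along $c$ is a $3$-sphere. Remove from it the interior of one of the two lifts of $P$, and call the remaining ball $Q$. It lies on the positive side of $f_a(D_j)$ and on the negative side of $f_b(D_j)$.

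Glue $Q$ along $f_a(D_j)$ to the top of the collar from $f_{a-\eta}$ to $f_a$. The new top surface is $f_b$. Attach to it the collar from $f_b$ to $f_{b+\eta}$. The result is homeomorphic to $\BS^2 \times [0,1]$, and its map to $\BS^3$ is a local embedding away from one copy of $c$.

Going around this copy of $c$, we pass through three sectors. The lower collar covers the negative side of $f_a$ once. The ball $Q$ covers $P$ once and the complement of $P$ twice. The upper collar covers the positive side of $f_b$ once. The negative side of $f_a$ and the positive side of $f_b$ together cover $P$ twice and its complement once. Hence the map is a $3$-fold cyclic branched covering near $c$.

This move changes the level function by $2\eta - u$. Given $a$ and $a'$, take $2m\eta = \delta/4$. Use a partition of unity to write the positive function $a + \delta/4 - a'$ as $u_1 + \cdots + u_m$, with $u_j$ positive exactly on the interior of $D_j$. Performing the $m$ moves in succession leads from $a$ to $a'$, and all the levels involved lie in $(-\delta,\delta)$.
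\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.fill}]
Parametrize $S$ so that the positive normal points out of $X$. The developed sphere misses a point of $\BS^3$. By Smale's theorem \cite{sma}, any two immersions $\BS^2 \to \BR^3$ are regularly homotopic. So Lemma \ref{lem.cobordism} gives a branched track from $S$ to a round sphere whose positive normal points into a round ball. Attach the track and then this ball.
\end{proof}

\subsection{Branched structures with prescribed holonomy}

Let $M^\circ$ denote the complement in $M$ of a closed ball.

\begin{proposition}
\label{prop.branched}
If $\rho$ satisfies condition (2) of Theorem \ref{thm.main}, then $M$ has a branched M\"obius structure whose branch curves are polygonal of order $3$ and lie in a ball, outside of which the holonomy is $\rho$.
\end{proposition}

\begin{proof}
The bundle $E_\rho$ has a section $s$, since its fiber is $2$-connected. The manifold $M^\circ$ is homotopy equivalent to a $2$-complex, over which rank-$3$ vector bundles are classified by $w_1$ and $w_2$. By (\ref{eqn.stable}), $TM^\circ \cong s^*\nu$.

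The theorem of Gromov \cite{gro} and Phillips \cite{phi} says that a map $s$ from an open manifold $V$ to a foliated manifold is homotopic to a map transverse to the foliation, provided there is a bundle epimorphism from $TV$ to the pull-back by $s$ of the normal bundle. Apply it to $\left. s \right|_{M^\circ}$ and the horizontal foliation of $E_\rho$. The resulting map lifts to a $\rho$-equivariant local diffeomorphism from the universal cover of $M^\circ$ to $\BS^3$. Restrict this M\"obius structure to the complement of a slightly larger open ball, and apply Proposition \ref{prop.fill}.
\end{proof}

\subsection{A branch curve with a dual sphere}

\begin{proposition}
\label{prop.Z}
There is a branched M\"obius structure $Z$ on $\BS^1 \times \BS^2$ whose branch curves are polygonal of order $3$, and one of which, $K_Z$, has a dual sphere.
\end{proposition}

\begin{proof}
Choose a smooth function $\chi : [0,\infty) \to [0,1]$, equal to $1$ on $[0,3]$ and to $0$ on $[6,\infty)$, with $|\chi'| \leq 1/2$. Define a truncated Enneper surface $\psi : \BC \to \BC \times \BR$ by
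$$ \psi(z) = \left( z^3/3 - \chi(|z|) \, \bar{z}, \ \chi(|z|) \, \mathrm{Re} \, z^2 \right) .$$
This is an immersion. For $|z| \leq 3$, its differential is $\xi \mapsto (z^2 \xi - \bar{\xi}, \, 2\, \mathrm{Re}(z\xi))$. If the first entry vanishes and $\xi \neq 0$, then $|z| = 1$ and $z\xi$ is real, so the second entry is nonzero. For $|z| \geq 3$, the differential of $\chi(|z|)\bar{z}$ has norm at most $4 < |z|^2$, so the first component of $\psi$ is a local diffeomorphism. For $|z| \geq 6$ we have $\psi(z) = (z^3/3,0)$.

Let $A \subset \BS^3$ be the vertical axis together with $\infty$. Take a tubular neighborhood $U$ of $A$ which has $\{ (\zeta,0) : |\zeta| \geq 7^3/3 \} \cup \{ \infty \}$ as a meridian disc, with $\partial U$ transverse to the horizontal plane. Let $T \to U$ be a $3$-fold cyclic cover branched along $A$. The circle $|z| = 7$ wraps three times around a meridian of $U$, so it is identified with a meridian of $T$. The immersed disc $|z| \leq 7$ leaves $\partial U$ transversely, toward the outside of $U$.

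Thicken this disc to an immersed $2$-handle attached to $T$, and smooth the corners. The result is $\BS^1 \times \BS^2$ minus an open ball. The core of $T$ has a dual sphere, consisting of the disc $|z| \leq 7$ and a meridian disc of $T$. After a M\"obius transformation we may assume $U \subset \BR^3$. Fill the boundary sphere by Proposition \ref{prop.fill}.
\end{proof}

The structure $Z$ is fixed from now on. A constant is called \emph{universal} if it does not depend on $M$, on the order $w$, or on the tube under consideration.

\section{Branch curves of odd order can be traded for handles}
\label{sec.remove}

The goal of this section is the following local statement.

\begin{theorem}
\label{thm.plug}
Let $T$ be a polygonal tube of type $(\kappa,U,w)$, with $w \geq 3$ odd. Then for some $j$ the manifold $T \cs jH$ carries an unbranched M\"obius structure which equals the given one near $\partial T$. Moreover,
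$$ j \leq c(\kappa,U) + c_0 w ,$$
where $c_0$ is universal and $c(\kappa,U)$ depends only on $\kappa$ and $U$.
\end{theorem}

\subsection{Capping round curves}

A \emph{block} for the size $(\lambda,R)$ is a compact, connected, oriented hyperbolic surface with three geodesic boundary components, of lengths $\lambda$, $1$, and $1$, such that the first has an embedded collar of width greater than $R$.

\begin{lemma}
\label{lem.block}
Every size admits a block. For sizes in a compact set, the blocks can be chosen of bounded genus.
\end{lemma}

\begin{proof}
Take a closed oriented hyperbolic surface $F$ with a nonseparating simple geodesic $\gamma$ of length $\lambda$. By Scott's theorem \cite{sco}, any compact subset of the annular cover of $F$ corresponding to $\gamma$ embeds in an intermediate finite cover of $F$. So in some finite cover, $\gamma$ has a lift of length $\lambda$ with an embedded neighborhood of radius $R+1$. This lift is nonseparating, as it is nonzero in homology. Cut along it, and attach to one side a pair of pants with boundary lengths $\lambda, 1, 1$.

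A small deformation of a block gives a block for any nearby size. The second claim follows by compactness.
\end{proof}

\begin{proposition}
\label{prop.cap}
Let $X_1, \ldots, X_n$ be compact, connected, oriented $3$-manifolds with branched M\"obius structures, each having at least one branch curve. Let $K_0, \ldots, K_m$ be all their branch curves. Assume that
\begin{itemize}
\item the $K_i$ are round of the same order $w$, and their rotations sum to zero;
\item $K_0$ lies in $X_n$ and has a dual sphere.
\end{itemize}
Let $g_i$ be the genus of a block for the size of $K_i$. Then for some $j \leq \sum_i (2g_i+1)$, the manifold
$$ X_1 \cs \cdots \cs X_n \cs jH $$
has an unbranched M\"obius structure which equals the given one near the boundary.
\end{proposition}

\begin{proof}
Glue the $m+1$ blocks in a cycle along their boundary components of length $1$. We obtain a connected, oriented hyperbolic surface $\Sigma$ of genus $g = 1 + \sum_i g_i$, with one boundary component $\partial_i$ for each $K_i$. Since the rotations sum to zero, there is a flat $\BR/2\pi w\BZ$-bundle over $\Sigma$ whose holonomy along $\partial_i$ is the rotation of $K_i$.

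Let $(\lambda_i,R_i)$ be the size of $K_i$, and choose $R_i' > R_i$ smaller than the width of the collar of $\partial_i$. Near distance $R_i'$ from $\partial_i$, the bundle is isomorphic to the tube of $K_i$ near the level $r = R_i'$. Remove the part $r > R_i'$ of each tube, remove the part of the bundle over the collar $r < R_i'$ of each $\partial_i$, and glue. The result is an oriented, unbranched M\"obius manifold. Topologically, the tubes have been replaced by $\Sigma \times \BS^1$, with the fiber glued to the meridian of each $K_i$.

It remains to identify this manifold. Write $X_n = X_n' \cs H$ as in (\ref{eqn.lightbulb}). Removing the tube of $K_0$ turns the summand $H$ into a solid torus $V$, in which the meridian of $K_0$ bounds a disc. Let
$$ W = V \cup_{\partial_0 \times \BS^1} (\Sigma \times \BS^1) .$$
An arc $a \subset \Sigma$ with both ends on $\partial_0$ determines a sphere in $W$, the union of $a \times \BS^1$ and two meridian discs of $V$. Choose $2g+m$ disjoint such arcs, cutting $\Sigma$ into a disc and $m$ annuli, one around each of $\partial_1, \ldots, \partial_m$. Cut $W$ along the corresponding spheres and fill in balls. The disc gives $\BS^3$, and the annulus around $\partial_i$ gives a solid torus $V_i$ whose meridian is the fiber. Therefore
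$$ W \cong V_1 \cs \cdots \cs V_m \cs (2g)H .$$

Gluing $V_i$ in place of the tube of $K_i$ restores that tube, since the meridians agree. Our manifold is thus obtained from $X_1, \ldots, X_{n-1}, X_n'$ and $(2g)H$ by gluing along $m+1$ spheres: one for each $V_i$, and one joining $V$ to $X_n'$. Of these, $n$ connect the pieces and the other $m+1-n$ add handles. Using one handle to restore $X_n$, we obtain the asserted manifold, with
$$ j = 2g+m-n = \sum_i (2g_i+1) + 1 - n . \qedhere $$
\end{proof}

\subsection{Adjusting the total rotation}

The first hypothesis of Proposition \ref{prop.cap} can always be arranged by adding auxiliary pieces.

\begin{lemma}
\label{lem.rotation}
There is a universal constant $c_1$ with the following property. For every $w$ and every $\alpha \in \BR/2\pi w\BZ$, there are at most $c_1 w$ branched structures on $4H$ whose branch curves are round of order $w$ and have total rotation $\alpha$. Each structure has at least one and at most $c_1$ branch curves, and their sizes lie in a universal compact set.
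\end{lemma}

\begin{proof}
Let $q_1$ be the quadrilateral with vertices $0$, $e_1$, $e_1+e_2$, $e_1+e_2+e_3$. Its angles $\tau_e$ are $\pi/4$, $\pi/2$, $\pi/4$, and $\pi/3$. No signed sum of these is a multiple of $\pi$. Rotating the last vertex about the diagonal from $0$ to $e_1+e_2$ gives a path $q_t$, $0 \leq t \leq 1$, of unknotted quadrilaterals with $q_0$ planar.

The $w$-fold cyclic cover of $\BS^3$ branched along $q_t$ is a $3$-sphere. Round it by Lemma \ref{lem.round}, making all choices continuously in $t$. We get branched structures on $4H$, in which the number of curves is fixed and the sizes stay in a compact set independent of $w$.

Their total rotation $\alpha_w(t) \in \BR/2\pi w\BZ$ is continuous in $t$, and reduces modulo $2\pi$ to $\alpha_1(t)$. By Lemma \ref{lem.round}, $\alpha_1(0) \equiv 0$ and $\alpha_1(1) \not\equiv 0$ modulo $\pi$. Hence a real lift of $\alpha_w$ covers an interval of some length $\epsilon > 0$ independent of $w$. Every element of $\BR/2\pi w \BZ$ is then a sum of $\lceil 2\pi w/\epsilon \rceil$ values of $\alpha_w$.
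\end{proof}

\subsection{Dual spheres in every odd order}

\begin{lemma}
\label{lem.Yw}
There is a universal constant $c_2$ such that, for each odd $w \geq 3$, there is a branched structure $Y_w$ on a connected sum of at most $c_2 w$ handles with exactly one branch curve. This curve is round of order $w$, has a universal size, and has a dual sphere.
\end{lemma}

\begin{proof}
Take a plane tree with $(w-1)/2$ vertices of valence $3$ and all other vertices of valence $1$. It has $w$ edges. Color its vertices alternately by $0$ and $1$. The tree is then the preimage of $[0,1]$ under a branched covering $P : \BS^2 \to \BC \cup \{ \infty \}$ of degree $w$. This covering has one point of local degree $w$ over $\infty$, and its other critical points are the $(w-1)/2$ trivalent vertices, which have local degree $3$ and lie over $\{0,1\}$.

The product of the round sphere with $\BR/\BZ$ is conformally flat. Pull back its structure by $P \times \mathrm{id}$. In polar coordinates about a point of the sphere, the product metric is
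$$ \sin^2 \phi \left( \frac{d\phi^2 + dt^2}{\sin^2 \phi} + d\theta^2 \right) ,$$
and the first term in parentheses is hyperbolic. So the branch curves are round, with a size that is fixed by choosing disjoint discs around $0$, $1$, and $\infty$.

Remove the tube of the curve over $\infty$. What remains is a solid torus $X_1$ with $(w-1)/2$ branch curves of order $3$. Apply Proposition \ref{prop.cap}, in order $3$, to the following pieces: $X_1$; the structure obtained by rounding all branch curves of $Z$, which supplies the dual sphere; and at most $3c_1$ structures from Lemma \ref{lem.rotation}, making the total rotation zero. By Lemma \ref{lem.block}, we get an unbranched structure on $X_1 \cs jH$, unchanged near $\partial X_1$, with $j$ at most a universal multiple of $w$.

Put back the tube over $\infty$. The manifold is now $(\BS^2 \times \BS^1) \cs jH$, and its only branch curve is $\{ \mathrm{pt} \} \times \BS^1$, which has a dual sphere.
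\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.plug}]
Round $T$ by Lemma \ref{lem.round}. Apply Proposition \ref{prop.cap}, in order $w$, to the rounded tube, to $Y_w$, and to at most $c_1 w$ structures from Lemma \ref{lem.rotation} chosen to make the total rotation zero. All pieces but the first are connected sums of handles, so the result is $T \cs jH$.

There are three contributions to $j$. The vertices of $\kappa$ and the blocks for the curves of the rounded tube contribute a number depending only on $\kappa$ and $U$. The manifold $Y_w$ and its block contribute at most $c_2 w$ plus a universal constant. The remaining pieces contribute at most $4c_1 w$ handles, together with at most $c_1^2 w$ blocks of universally bounded genus.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

Assume (2). Take the branched structure of Proposition \ref{prop.branched} and apply Theorem \ref{thm.plug} to each of its tubes. All changes occur inside a ball of $M$, so we obtain a M\"obius structure on $M \cs kH$ as in (1).

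Conversely, assume (1). The developing map gives a section of $E_\rho$ over $M^\circ$ transverse to the horizontal foliation. By (\ref{eqn.stable}), $TM^\circ \oplus \BR \cong V_\rho$ over $M^\circ$. Restriction to $M^\circ$ is injective on $H^i(M;\BZ/2)$ for $i \leq 2$, and (2) follows. \qed

\begin{proof}[Proof of Corollary \ref{cor.stable}]
Let $\rho$ send orientation-preserving loops to the identity, and orientation-reversing loops to the map $x \mapsto -x$ of $\BR^3$. Then $V_\rho$ is the sum of a trivial line and three copies of the orientation line bundle. Hence $w_1(\rho) = w_1(M)$ and $w_2(\rho) = w_1(M)^2$. In dimension three, Wu's formula gives $w_2(M) = w_1(M)^2$. So Theorem \ref{thm.main} applies, and further handles can be added by \cite{kul}.
\end{proof}

\begin{remark}
\label{rem.kleinian}
A meridian of $\partial T$ is null-homotopic in $T \cs jH$, and it develops $w$-to-one onto its image. A M\"obius manifold containing such a piece cannot be the quotient of a domain in $\BS^3$. Taking $M = \BS^3$ and $\rho$ trivial, we see that $kH$ carries non-Kleinian M\"obius structures for large $k$.
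\end{remark}

\section{Counting handles, and passage to finite covers}
\label{sec.covers}

The term $c(\kappa,U)$ in Theorem \ref{thm.plug} does not grow with $w$. We will arrange for many copies of $M$ to share two branch curves of large order, so that this term is paid only twice.

\subsection{Making the branch locus connected}

\begin{lemma}
\label{lem.knot}
Every closed, connected, oriented $3$-manifold $M$ has a branched M\"obius structure with exactly one branch curve, which is polygonal of order $3$.
\end{lemma}

\begin{proof}
Since $M$ is parallelizable, Proposition \ref{prop.branched} applies to the trivial representation. The developing map is then a branched covering $p : M \to \BS^3$. Its degree $d$ is at least $5$, because each ball $Q$ in the proof of Lemma \ref{lem.cobordism} maps onto $\BS^3$ and at least five of them are used. Perturb $p$ inside the tubes so that the polygons are pairwise disjoint. Then $p$ is branched over a link, and every meridian acts on the sheets by a $3$-cycle. A transitive group generated by $3$-cycles is alternating, so the monodromy group is $A_d$.

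Suppose the link has two distinct components. Join them by an embedded arc, and let $a$ and $b$ be the monodromies of the meridians at its two ends, based at its midpoint. By changing the arc, we can conjugate $b$ by any element of $A_d$. We may therefore number the sheets so that $a = (1\,2\,3)$ and $b = (3\,4\,5)$.

A neighborhood of the arc is a ball $D^2 \times [0,1]$ meeting the link in two vertical strands. Replace these strands by five half-twists. A half-twist acts on the monodromy by $\sigma(a,b) = (aba^{-1},a)$, and $\sigma^2$ is conjugation by $ab$. A direct computation gives $ababa = babab$, which implies $\sigma^5(a,b) = (a,b)$. The covering over the outside of the ball therefore extends over the new tangle.

Both the old and the new tangle are braids. In both cases, the preimage of the ball is the product of $[0,1]$ with the branched cover of $D^2$ determined by $(a,b)$. That cover consists of $d-5$ trivial sheets and one connected surface of Euler characteristic $5-2-2 = 1$, so it is a union of discs. Thus we have removed balls from $M$ and glued balls back, and the oriented manifold is unchanged.

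As five is odd, the two components have merged. Repeat until the link is a knot. Each point of the knot has exactly one ramified preimage, so there is a single branch curve.
\end{proof}

\subsection{Proof of Theorem \ref{thm.ratio}}

Give $M$ the structure of Lemma \ref{lem.knot}. Join its branch curve to $K_Z \subset Z$ by a neck, at interior points of edges and away from the dual sphere of $K_Z$. We get a branched structure on $X = M \cs H$ in which these two curves have merged into one curve $K$, with a dual sphere.

In the notation of \S \ref{sec.necks}, $K$ develops onto the union of the part of one polygon outside $B$ and the image under $\varphi$ of the part of the other outside $B'$. This is a tame knot, so we may take $K$ to be polygonal of order $3$. The other branch curves of $X$ are those of $Z$ other than $K_Z$. By Theorem \ref{thm.plug}, they can be removed at the cost of a universal number $c_3$ of handles.

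By (\ref{eqn.lightbulb}), we have $X = X' \cs (\BS^1 \times \BS^2)$ with $K = \BS^1 \times \{ x_0 \}$. Uniqueness of the oriented prime decomposition \cite{mil} gives $X' \cong M$. Let $K^* = \BS^1 \times \{ x_1 \}$, with $x_1$ so close to $x_0$ that $K^*$ lies in the tube of $K$. After a small isotopy, $K^*$ develops homeomorphically onto a polygonal knot $\kappa^*$. Fix disjoint tubes around $K$ and $K^*$, of types $(\kappa,U,3)$ and $(\kappa^*,U^*,1)$.

Let $N \geq 3$ be odd. The $N$-fold cyclic cover of $\BS^2$ branched at $x_0$ and $x_1$ induces an $N$-fold cover $X_N \to X$ branched along $K \cup K^*$. The summand $X'$ lifts to $N$ copies of itself, so
$$ X_N \cong NM \cs H .$$
The pulled-back structure has one tube of type $(\kappa,U,3N)$, one tube of type $(\kappa^*,U^*,N)$, and $N$ copies of each of the other tubes of $X$. All the orders are odd. By Theorem \ref{thm.plug}, $NM \cs kH$ is conformally flat for some
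$$ k \leq 1 + c(\kappa,U) + c(\kappa^*,U^*) + (4c_0 + c_3) N .$$

Set $C = 4c_0 + c_3 + 1$. The right-hand side is at most $CN$ for all large odd $N$. A large even number is a sum of two large odd numbers, and conformal flatness is preserved by connected sums and by adding handles \cite{kul}. The theorem follows. \qed

\subsection{Proof of Theorem \ref{thm.virtual}}

We use two consequences of geometrization \cite{mt}: a closed $3$-manifold with finite fundamental group is covered by $\BS^3$, and $3$-manifold groups are residually finite \cite{hem}.

Let $M$ be closed and not aspherical. After passing to a double cover, we may assume it is oriented. If $\pi_1(M)$ is finite, then $M$ is covered by $\BS^3$. Otherwise $\pi_2(M) \neq 0$, and by the sphere theorem either $M \cong H$, or $M = M_1 \cs M_2$ with both fundamental groups nontrivial. Only the last case needs an argument.

Choose finite quotients $F_i$ of $\pi_1(M_i)$, of orders $d_i \geq 2$, with $F_i = \pi_1(M_i)$ whenever that group is finite. Let $M_i' \to M_i$ be the corresponding covers. The cover of $M$ associated to $\pi_1(M) \to F_1 \times F_2$ consists of $d_2$ punctured copies of $M_1'$ and $d_1$ punctured copies of $M_2'$, glued along spheres in the pattern of a complete bipartite graph. It is therefore
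$$ M' = d_2 M_1' \cs d_1 M_2' \cs hH, \qquad h = (d_1-1)(d_2-1) .$$

If $\pi_1(M_i)$ is finite, then $M_i' = \BS^3$ and its copies may be omitted. Let $n$ be the number of copies that remain. If $n=0$, then $M' = hH$ is conformally flat.

Otherwise, residual finiteness lets us take $d_i$ as large as we like whenever $\pi_1(M_i)$ is infinite, and we can arrange that
$$ h - 1 \geq \lceil C \rceil \, n .$$
Indeed, if both groups are infinite, then $n = d_1+d_2$, while $h$ grows like $d_1 d_2$. If only $\pi_1(M_1)$ is infinite, then $n = d_2$ is fixed, while $h \geq d_1 - 1$. The remaining case is symmetric.

Finally, take the $N$-fold cyclic cover of $M'$ dual to one of its handles. It is
$$ (Nd_2) M_1' \cs (Nd_1) M_2' \cs \bigl( N(h-1)+1 \bigr) H .$$
There are at least $\lceil C \rceil$ handles for each copy of a nontrivial $M_i'$. For large $N$, Theorem \ref{thm.ratio}, applied to each nontrivial $M_i'$, exhibits this cover as a connected sum of conformally flat manifolds. It is conformally flat by \cite{kul}. \qed

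\end{document}
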